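\documentclass[10pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\uF}{u_{\mathrm{F}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\def\e{\varepsilon}
\def\l{\lambda}
\def\n{\nabla}
\def\p{\partial}
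\def\O{\Omega}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Compressible Navier-Stokes limit]{The global compressible Navier-Stokes limit of a kinetic Fokker-Planck-Alignment equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We derive the isothermal compressible Navier-Stokes system with viscosity proportional to the density from the Fokker-Planck-Alignment equation with Favre-filtered communication. The limit is that of weak noise on a large torus, and no penalization is added to the model. Convergence to a weak solution holds along subsequences, globally in time, in every dimension, and for large data with vacuum. As long as the fluid system has a classical solution, the whole family converges to it. We also prove relaxation to the Maxwellian uniformly in the limit, with no hypothesis on the density of the flock at positive times.

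The main tool is a Bresch-Desjardins entropy at the kinetic level. The Fisher information of the density is replaced by the entropy that the density loses under the communication filter. We control this quantity through the Jacobian of the stochastic flow of agents.
\end{abstract}

\maketitle

\section{Background and Motivation}

A large flock whose members communicate over short distances is expected to move like a fluid. The purpose of this paper is to identify that fluid for one of the standard noisy alignment models, and to justify the description for all time.

In \cite{S-hypo} Shvydkoy introduced the Fokker-Planck-Alignment equation
\begin{equation}\label{e:orig}
\p_t F+v\cdot\n_xF=\sigma\Delta_vF+\n_v\cdot\big((v-U)F\big).
\end{equation}
Here $\rho=\int F\dd v$ is the density, $j=\rho u=\int vF\dd v$ is the momentum, and agents steer towards the mollified Favre filtration of the velocity,
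\begin{equation}\label{e:filter}
\uF=\frac{j_\phi}{\rho_\phi},\qquad U=(\uF)_\phi .
\end{equation}
The subscript denotes convolution with the communication kernel. Like the Cucker-Smale model \cite{CS}, this protocol conserves momentum. Exponential relaxation to the Maxwellian on a fixed torus was obtained in \cite{S-hypo} for flocks that remain hydrodynamically dense. Unconditional results for related protocols followed in \cite{S-EA,S-gwp}.

To see collective motion on scales much larger than the communication range, we place \eqref{e:orig} on a torus of side $1/\e$ and take weak noise, $\sigma=\e^2$. The function $f^\e(t,x,v)=\e^nF(t/\e^2,x/\e,\e v)$ lives on the unit torus $\O=\R^n/\Z^n$ and solves
\begin{equation}\label{e:FPA}
\p_tf^\e+v\cdot\n_xf^\e=\frac1{\e^2}\n_v\cdot\big(\n_vf^\e+(v-U)f^\e\big).
\end{equation}
The field $U$ is still given by \eqref{e:filter}, where from now on
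\[
h_\phi(x)=\int_{\R^n}h(x+\e z)\phi(z)\dd z .
\]
For smooth fields and a radial kernel of unit mass, Taylor expansion gives
\[
\e^{-2}\rho(U-u)\to\nu\,\n\cdot(\rho\n u),\qquad \nu=\frac1n\int_{\R^n}|z|^2\phi(z)\dd z .
\]
The formal limit of \eqref{e:FPA} is therefore the isothermal compressible Navier-Stokes system
\begin{equation}\label{e:NS}
\begin{split}
\p_t\rho+\n\cdot(\rho u)&=0,\\
\p_t(\rho u)+\n\cdot(\rho u\otimes u)+\n\rho&=\nu\,\n\cdot(\rho\n u).
\end{split}
\end{equation}

Let us review what is known about limits of this kind. For kinetic alignment models, Euler-Alignment systems were derived by Karper, Mellet and Trivisa \cite{KMT}, Figalli and Kang \cite{FK}, Shvydkoy \cite{S-hypo,S-EA}, and recently Shvydkoy and Tan \cite{ST}. These works add a strong local relaxation to the equation and use the relative entropy method. They require a smooth solution of the limiting system and stop when it breaks down. Viscous equations were obtained formally from a noisy Cucker-Smale model by Barbaro and Degond \cite{BaD}. Correa and Olivera \cite{CO} derived a compressible Navier-Stokes system from particles, again assuming a regular limit.

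For the Boltzmann equation, a global limit to Leray solutions of the \emph{incompressible} Navier-Stokes system was proved by Golse and Saint-Raymond \cite{GSR}. The compressible system appears there only as a correction to the Euler equations, since at fixed Mach number the viscosity vanishes with the mean free path, see \cite{BGL}. Equation \eqref{e:FPA} escapes this restriction because momentum is exchanged over the distance $\e$, which is much longer than the mean free path $\e^2$.

The obstacle to a global result is compactness. The viscosity in \eqref{e:NS} degenerates in vacuum, and the entropy of \eqref{e:FPA} gives no control on oscillations of the density. For the fluid system this control comes from the entropy of Bresch and Desjardins \cite{BD}, which bounds $\n\sqrt\rho$ in $L^2$. Concentration of kinetic energy is excluded by the estimate of Mellet and Vasseur \cite{MV}. Both rest on exact cancellations, and it is difficult even to design an approximation that respects them. This was done for pressures $\rho^\gamma$, $\gamma>1$, in dimensions two and three by Vasseur and Yu \cite{VY} and Li and Xin \cite{LX}; see \cite{CCH} for isothermal fluids. Nonlocal versions of the Bresch-Desjardins entropy are known in one dimension \cite{CDS}.

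We will show that the kinetic equation \eqref{e:FPA} has both estimates, in every dimension. To our knowledge, this gives the first derivation of global large-data weak solutions of a multi-dimensional compressible Navier-Stokes system from a purely kinetic equation.

\section{Main results}

Let $n\geq1$. We assume that $\phi\in C^\infty(\R^n)$ is positive and radial, and that for some $q>2$
\begin{equation}\label{e:kernel}
\int\phi\dd z=1,\qquad \int|z|^q\phi\dd z<\infty,\qquad |\n^k\phi|\leq C_k\phi\quad(k\geq1).
\end{equation}
We write $L=C_1$. Up to normalization, this covers the exponentially localized kernel $e^{-\sqrt{1+|z|^2}}$ and the Cucker-Smale kernels $(1+|z|^2)^{-\ell/2}$ in the whole range $\ell>n+2$ in which $\nu$ is finite.

Let $\mu(v)=(2\pi)^{-n/2}e^{-|v|^2/2}$. The initial data are local Maxwellians $f^\e_0=\rho_0^\e(x)\mu(v-u_0^\e(x))$, where $\rho^\e_0$ is a smooth positive probability density and $u_0^\e$ is smooth. We assume that, for an arbitrarily large constant $K$,
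\begin{equation}\label{e:data}
\|\n\sqrt{\rho_0^\e}\|_{2}\leq K,\qquad \|u_0^\e\|_{L^p(\rho_0^\e)}\leq K\sqrt p\quad(p\geq2),\qquad \e\|\n u_0^\e\|_\infty\leq K,
\end{equation}
and that $\sqrt{\rho_0^\e}\to\sqrt{\rho_0}$ and $\sqrt{\rho_0^\e}u_0^\e\to\sqrt{\rho_0}u_0$ in $L^2(\O)$.

Any fixed smooth pair with positive density is admissible. More generally, the limit can be any probability density with $\sqrt{\rho_0}\in H^1$, vacuum included, together with any $u_0$ such that $\int\rho_0e^{c|u_0|^2}<\infty$ for some $c>0$. To approximate such a pair, truncate $u_0$ at height $\e^{-1/2}$, then mollify the density and Favre-filter the velocity at scale $\sqrt\e$.

We use the convention $(\n u)_{ik}=\p_ku_i$ and the Frobenius norm for matrices. The viscous term is interpreted in the standard way, see \cite{LV}. Denote
\[
H(\rho)=\int_\O\rho\log\rho\dd x,\qquad \cE(\rho,u)=H(\rho)+\frac12\int_\O\rho|u|^2\dd x .
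\]

\begin{definition}
A pair $(\rho,u)$ is a \emph{global weak solution} of \eqref{e:NS} if $\sqrt\rho\in L^\infty(\R^+;H^1)$, $\sqrt\rho u\in L^\infty(\R^+;L^2)$, and there is a matrix field $\sT\in L^2(\R^+\times\O)$, which stands for $\sqrt\rho\n u$, with the following properties. First,
\begin{equation}\label{e:T}
\sqrt\rho\,\sT=\n(\rho u)-2\sqrt\rho u\otimes\n\sqrt\rho .
\end{equation}
Second, \eqref{e:NS} holds in distributions on $[0,\infty)\times\O$ with data $(\rho_0,\rho_0u_0)$ and with $\sqrt\rho\,\sT$ in place of $\rho\n u$. Third, for a.e.\ $t>0$,
\begin{equation}\label{e:energy}
\cE(\rho,u)(t)+\nu\int_0^t\|\sT\|_2^2\dd\tau\leq\cE(\rho_0,u_0).
\end{equation}
\end{definition}

For each $\e$ the equation \eqref{e:FPA} has a unique global classical solution $f^\e$, see Section~\ref{s:ent}. We denote its density and velocity by $\rho^\e,u^\e$.

\begin{theorem}\label{t:main}
Every sequence $\e\to0$ has a subsequence along which, for all $T>0$,
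\begin{equation}\label{e:conv}
\begin{aligned}
f^\e&\to\rho\,\mu(v-u)&&\text{in }L^2(0,T;L^1(\O\times\R^n)),\\
\rho^\e&\to\rho&&\text{in }C([0,T];L^1(\O)),\\
\sqrt{\rho^\e}u^\e&\to\sqrt\rho u&&\text{in }L^2((0,T)\times\O),
\end{aligned}
\end{equation}
where $(\rho,u)$ is a global weak solution of \eqref{e:NS}. Moreover, $\n\sqrt\rho\in L^2(\R^+\times\O)$, and $\|u(t)\|_{L^p(\rho(t))}\leq C\sqrt{p(1+t)}$ for all $p\geq2$ and a.e.\ $t$.
\end{theorem}

The existence of the weak solution is part of the conclusion. The next result shows that the limit agrees with the classical theory.

\begin{theorem}\label{t:strong}
Let $(\varrho,w)$ be a smooth solution of \eqref{e:NS} on $[0,T]\times\O$ with $\varrho>0$ and unit mass, and let $f_0^\e=\varrho(0)\mu(v-w(0))$. Then \eqref{e:conv} holds on $[0,T]$ for the whole family, with $(\rho,u)=(\varrho,w)$.
\end{theorem}

The estimates also show that relaxation survives the limit.

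\begin{theorem}\label{t:relax}
Let $\bar u^\e=\int\rho_0^\e u_0^\e\dd x$ and $0<\alpha<1/n$. For all small $\e$ and all $t>0$,
\[
\|f^\e(t)-\mu(v-\bar u^\e)\|^2_{L^1}\leq C(t^{-\alpha}+\e^\alpha),
\]
where $C$ depends only on $n,\phi,K,\alpha$. In particular, the convergence of densities in Theorem~\ref{t:main} is uniform on $[0,\infty)$.
\end{theorem}

In the variables of \eqref{e:orig}, the flock thus relaxes on the time scale $1/\sigma$, the square of the size of the environment.

Finally, one can start from the agents. Let $(x_i,v_i)$, $i\leq N$, be initially independent with law $f_0^\e$, and let
\begin{equation}\label{e:agents}
\mathrm{d}x_i=v_i\dd t,\qquad \mathrm{d}v_i=\e^{-2}\big(U^N(x_i)-v_i\big)\dd t+\sqrt2\,\e^{-1}\dd B_i .
\end{equation}
Here the $B_i$ are independent Brownian motions, and $U^N$ is the field \eqref{e:filter} of the empirical measure $f^{\e,N}=\frac1N\sum\delta_{(x_i,v_i)}$.

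\begin{corollary}\label{c:agents}
There are numbers $N(\e)$ such that, along the subsequence of Theorem~\ref{t:main} and for $N\geq N(\e)$, the bounded Lipschitz distance between $f^{\e,N}(t)$ and $\rho\,\mu(v-u)$ tends to zero in $L^1(0,T)$ in probability, for every $T$.
\end{corollary}

Let us state the limits of these results. Condition \eqref{e:kernel} excludes compactly supported and Gaussian kernels, because we use the tail to bound $\uF$ near vacuum. Uniqueness of the limit is claimed only for as long as a classical solution exists. The threshold $N(\e)$ is not quantified.

The proof is built around the quantity
\begin{equation}\label{e:F}
\cF=\frac{H(\rho)-H(\rho_\phi)}{\e^2},
\end{equation}
which is a nonlocal version of $\frac\nu2\int|\n\rho|^2/\rho$. Since $\rho_\phi$ is transported by $\uF$, the second mollification in \eqref{e:filter} gives the exact law
\begin{equation}\label{e:Hphi}
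\ddt H(\rho_\phi)=\int_\O\uF\cdot\n\rho_\phi\dd x=-\int_\O\rho\,\n\cdot U\dd x .
\end{equation}
The entropy $H(\rho)$ would change at the same rate if agents moved with velocity $U$. They differ from such tracers by noise and by inertia. Noise can only lower $H(\rho)$. Inertia changes the rate of expansion of the flow by $\e^2$ times the sum of a time derivative and a term quadratic in $\n U$, and the latter is paid for by the alignment dissipation. This is proved in Section~\ref{s:BD}. The argument requires the flow to have no caustics, which follows from the Gaussian velocity bound of Section~\ref{s:mom}.

\section{Entropy and increments}\label{s:ent}

In Sections~\ref{s:ent}--\ref{s:BD} we drop the superscript $\e$ and write $\l=\e^{-2}$. Constants depend only on $n,\phi,K$ unless indicated otherwise.

The filter is the convolution on $\O$ with $\phi_\e(x)=\e^{-n}\sum_{k\in\Z^n}\phi((x+k)/\e)$. This kernel is smooth and positive, and $|\n\phi_\e|\leq L\e^{-1}\phi_\e$. Hence
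\begin{equation}\label{e:contrast}
\max\phi_\e\leq e^{L\sqrt n/\e}\min\phi_\e,\qquad |\n\log\rho_\phi|\leq L/\e .
\end{equation}

We use two facts from \cite[Sections 3 and 6]{S-hypo}. For a smooth positive kernel on the torus, and data in the Sobolev spaces of large order with polynomial weights in $v$, the equation has a unique global solution in the same spaces. Moreover, the entropy $\cH=\int f\log(f/\mu)\dd x\dd v$ satisfies
\begin{equation}\label{e:elaw}
\ddt\cH=-\l(\cI+\cA),\qquad \cI=\int\frac{|\n_vf+(v-U)f|^2}{f}\dd x\dd v,\qquad \cA=\int_\O\big(\rho_\phi|\uF|^2-\rho|U|^2\big)\dd x .
\end{equation}
The difference $\cH-\cE(\rho,u)$ is the entropy of $f$ relative to $\rho\mu(v-u)$. By the Csisz\'ar-Kullback and Gaussian log-Sobolev inequalities,
\begin{equation}\label{e:LS}
\tfrac12\|f-\rho\mu(v-u)\|_{L^1}^2\leq\cH-\cE(\rho,u)\leq\tfrac12\cI .
\end{equation}

On the space of pairs $(x,z)\in\O\times\R^n$ consider the probability measure $\mathrm{d}m=\phi(z)\dd z\dd x$, with $L^2$-norm $\|\cdot\|_m$. We always write $\xi=x+\e z$. Set $s=\sqrt\rho$ and $\bar s=\sqrt{\rho_\phi}$, and introduce the increments
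\[
a(x,z)=s(x)\frac{\uF(\xi)-u(x)}{\e},\qquad b(x,z)=\frac{\bar s(\xi)-s(x)}{\e}.
\]
We have $\cA=\int\rho(x)|\uF(\xi)-U(x)|^2\dd m$ and $\cI\geq\int\rho|u-U|^2$. Therefore $\e^2\|a\|_m^2=\cA+\int\rho|u-U|^2\leq\cA+\cI$, and \eqref{e:elaw} gives
\begin{equation}\label{e:diss}
\cE(\rho,u)(t)+\int_0^t\|a\|_m^2\dd\tau\leq\cE(\rho,u)(0)\leq C,\qquad \int_0^\infty\cI\dd t\leq C\e^2 .
\end{equation}
Since $H(\rho)\geq0$, we also have
\begin{equation}\label{e:kin}
\int_\O\rho_\phi|\uF|^2\dd x+\e^2\|a\|_m^2=\int_\O\rho|u|^2\dd x\leq C .
\end{equation}

The increments control the gradients of the filtered quantities. Let
\[
\cJ=\int_\O\frac{|\n\rho_\phi|^2}{\rho_\phi}\dd x=4\|\n\bar s\|_2^2 .
\]

\begin{lemma}\label{l:incr}
We have
\begin{gather}
s\n U=-\int a\otimes\n\phi(z)\dd z,\qquad \int_\O\rho|\n U|^2\dd x\leq L^2\|a\|_m^2,\label{e:gradU}\\
\cJ\leq4L^2\|b\|_m^2,\qquad \|b\|_m^2\leq\cF,\qquad \|\n j_\phi\|_1\leq L\|a\|_m+C\sqrt\cJ.\label{e:gradrho}
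\end{gather}
\end{lemma}
\begin{proof}
For any $h$ and any constant $c$,
\begin{equation}\label{e:deriv}
\n h_\phi(x)=-\frac1\e\int\big(h(x+\e z)-c\big)\otimes\n\phi(z)\dd z .
\end{equation}
Taking $h=\uF$ and $c=u(x)$ gives \eqref{e:gradU}. Now fix $\xi$ and put $x=\xi-\e z$. The same formula gives
\[
\n\rho_\phi(\xi)=-\int b\,\big(s(x)+\bar s(\xi)\big)\n\phi\dd z,\qquad
\n j_\phi(\xi)=\uF\otimes\n\rho_\phi(\xi)-\int s\,a\otimes\n\phi\dd z .
\]
Since $\int s(x)^2\phi\dd z=\bar s(\xi)^2$, the Cauchy-Schwarz inequality and \eqref{e:kin} yield the first and last bounds in \eqref{e:gradrho}. Finally,
\[
\e^2\cF=\int\rho(x)\log\frac{\rho(x)}{\rho_\phi(\xi)}\dd m
\]
is a relative entropy of two probability densities. It dominates their squared Hellinger distance $\e^2\|b\|_m^2$.
\end{proof}

The next lemma shows that $\cF$ is initially bounded.

\begin{lemma}\label{l:F0}
For every smooth positive density, $\cF\leq C\|\n\sqrt\rho\|_2^2$.
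\end{lemma}
\begin{proof}
Let $\Ent$ denote entropy with respect to $\phi(z)\dd z$, so that $\e^2\cF=\int_\O\Ent\big(s(x+\e\,\cdot)^2\big)\dd x$. Fix $x$, and put $h(z)=s(x+\e z)-s(x)$ and $h_1=h\sqrt\phi$. Rothaus' lemma \cite[Lemma 5.1.4]{BaGL} states that $\Ent((h+c)^2)\leq\Ent(h^2)+2\int h^2\phi$ for every constant $c$. The Euclidean log-Sobolev inequality \cite[Theorem 8.14]{LL} gives $\int h_1^2\log(h_1^2/\|h_1\|_2^2)\leq\frac1\pi\int|\n h_1|^2$. Together with $|\n\phi|\leq L\phi$, they imply
\[
\Ent\big(s(x+\e\,\cdot)^2\big)\leq C\int\Big(|\n h|^2+h^2(1+|\log\phi|)\Big)\phi\dd z .
\]
Now $\int_\O|\n_zh|^2\dd x=\e^2\|\n s\|_2^2$ and $\int_\O h^2\dd x\leq\e^2|z|^2\|\n s\|_2^2$. The integral $\int|z|^2\phi|\log\phi|\dd z$ is finite because $\phi$ is bounded and $q>2$.
\end{proof}

\section{Velocity moments}\label{s:mom}

We separate the velocity of an agent into a thermal part and a collective part. Let $X_0$ have law $\rho(0)$. Let $Z$ be an independent stationary Ornstein-Uhlenbeck process,
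\[
\mathrm{d}Z=-\l Z\dd t+\sqrt{2\l}\dd B,\qquad \E\,Z_\tau\otimes Z_t=e^{-\l|t-\tau|}\I .
\]
Define $X,W$ by
\begin{equation}\label{e:flow}
\dot X=W+Z,\qquad \dot W=\l\big(U(t,X)-W\big),\qquad W_0=u(0,X_0).
\end{equation}
The field $U$ is deterministic, continuous in $t$ and smooth in $x$. The process $V=W+Z$ satisfies $\mathrm{d}V=\l(U-V)\dd t+\sqrt{2\l}\dd B$. By uniqueness for the linear Fokker-Planck equation, $(X_t,V_t)$ has law $f(t)$. We write $\|\cdot\|_p$ also for the $L^p$-norm of a random variable.

\begin{proposition}\label{p:mom}
There are $c_0,\e_0>0$ such that for $\e<\e_0$ and $t\leq T_\e:=c_0/\e$,
\begin{equation}\label{e:mom}
\|\uF(t)\|_{L^p(\rho_\phi)}\leq\|V_t\|_p\leq C\sqrt{p(1+t)}\quad(p\geq2),\qquad \|\n U(t)\|_\infty\leq\l/16 .
\end{equation}
\end{proposition}

The thermal velocity enters $U$, and so it forces $W$ with the large coefficient $\l$. The following lemma shows that this force acts as a pressure of order one.

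\begin{lemma}\label{l:pressure}
Suppose that $\|\n U\|_\infty\leq\l/8$ on $[0,t]$. Then for every $\psi\in C^1(\O;\R^n)$,
\[
\l\,\big|\E\,Z_t\cdot\psi(X_t)\big|\leq2\sqrt n\;\E|\n\psi(X_t)| .
\]
\end{lemma}
\begin{proof}
For $\tau\leq t$ write $Z_\tau=e^{-\l(t-\tau)}Z_t+Z^\perp_\tau$. The Gaussian process $Z^\perp$ is independent of $Z_t$. Keep $X_0$ and $Z^\perp$ fixed, and let $Y_\tau,S_\tau$ be the derivatives of $X_\tau,W_\tau$ with respect to $Z_t$. They vanish at $\tau=0$ and satisfy
\[
\dot Y=S+e^{-\l(t-\tau)}\I,\qquad \dot S=\l(\n U\,Y-S).
\]
Hence $y=|Y|+2|S|/\l$ obeys $\dot y\leq\frac\l4y+\sqrt n\,e^{-\l(t-\tau)}$, so that $|Y_t|\leq\frac{4\sqrt n}{3\l}$. Gaussian integration by parts in $Z_t$ gives $\E\,Z_t\cdot\psi(X_t)=\E\tr(\n\psi(X_t)Y_t)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:mom}]
We first work on an interval $[0,t_*]$, $t_*\leq c_0/\e$, on which $\|\n U\|_\infty\leq\l/8$. At a fixed time let $\xi=X+\e z$, where $z$ is independent of everything else and has density $\phi$. Then $\xi$ has law $\rho_\phi$ and $\uF(\xi)=\E[V|\xi]$. The first inequality in \eqref{e:mom} is thus Jensen's inequality.

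Let $(X',W',Z')$ be a copy of $(X,W,Z)$ that is conditionally independent of it given $\xi$. Put $\beta(w)=|w|^{p-2}w$. Since $U(X)$ is the average of $\uF(\xi)$ over $z$, and the two copies are exchangeable,
\[
\frac1p\ddt\E|W|^p=\l\,\E\,\beta(W)\cdot(W'+Z'-W)=-\frac\l2\cD+\l\,\E\,\beta(W')\cdot Z,
\]
where $\cD=\E(\beta(W)-\beta(W'))\cdot(W-W')\geq0$. All terms are finite, because $W$ is bounded for fixed $\e$ and $t$.

Let $h(\xi)=\E[\beta(W')|\xi]$ and $\psi=h_\phi$. Then $\E\,\beta(W')\cdot Z=\E\,h(\xi)\cdot Z=\E\,\psi(X)\cdot Z$. By \eqref{e:deriv} with $c=\beta(W)$,
\[
\E|\n\psi(X)|\leq\frac L\e\,\E|h(\xi)-\beta(W)|\leq\frac L\e\,\E|\beta(W')-\beta(W)| .
\]
The matrix $\n\beta(w)$ is symmetric and lies between $0$ and $p|w|^{p-2}\I$. Averaging it over a segment, we find
\[
|\beta(w)-\beta(w')|^2\leq p\big(|w|^{p-2}+|w'|^{p-2}\big)\,(\beta(w)-\beta(w'))\cdot(w-w').
\]
So Lemma~\ref{l:pressure} gives
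\[
\frac1p\ddt\E|W|^p\leq-\frac{\cD}{2\e^2}+\frac C\e\big(p\,\cD\,\E|W|^{p-2}\big)^{1/2}\leq Cp\,\|W\|_p^{p-2},
\]
with $C$ independent of $p$. Thus $\|W_t\|_p^2\leq K^2p+Cpt$. As $\|Z_t\|_p\leq C\sqrt p$, the bound on $V$ follows on $[0,t_*]$.

It remains to improve the bound on $\n U$. By \eqref{e:contrast}, at every point
\[
|\uF|^p\leq\frac{\E\,|V|^p\phi_\e(\cdot-X)}{\E\,\phi_\e(\cdot-X)}\leq e^{L\sqrt n/\e}\,\E|V|^p .
\]
The choice $p=1/\e$ yields $\|\uF\|_\infty\leq C\sqrt{(1+t)/\e}$. Therefore
\[
\|\n U(t)\|_\infty\leq L\e^{-1}\|\uF\|_\infty\leq C\l\sqrt{\e+c_0}\leq\l/16
\]
if $c_0$ and $\e_0$ are small. At $t=0$ this computation uses only \eqref{e:data}. By continuity we may take $t_*=T_\e$.
\end{proof}

\section{The Bresch-Desjardins entropy}\label{s:BD}

Let $t\leq T_\e$. Define
\[
G=(\n\log\rho_\phi)_\phi,\qquad \tilde U=U-2\e^2G .
\]
The field $\tilde U$ is a filtered version of Nelson's backward drift \cite{Nelson}. Jensen's inequality, integration by parts and \eqref{e:deriv} give
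\begin{equation}\label{e:G}
\int\rho|G|^2\leq\cJ,\qquad \int\rho\,\n\cdot G=-\cJ,\qquad \int\rho|\n\tilde U-\n U|^2\leq4L^2\e^2\cJ .
\end{equation}
By \eqref{e:contrast}, $\|\n\tilde U\|_\infty\leq\l/16+2L^2\leq\l/8$ for small $\e$.

Along the trajectory $X$ consider the matrix Riccati equation
\begin{equation}\label{e:Ric}
\e^2(\dot A+A^2)+A=\n\tilde U(t,X_t),\qquad A_0=\n u(0,X_0).
\end{equation}
Equations of this type are familiar from critical thresholds in flocking \cite{TT} and from the theory of inertial particles \cite{Maxey}. We have $|A_0|\leq K/\e<\l/4$ and $\ddt|A|\leq|A|^2-\l|A|+\l^2/8$. The right side is negative at $|A|=\l/4$. So along any continuous path the solution exists on $[0,T_\e]$ and satisfies
\begin{equation}\label{e:Abound}
\e^2|A|\leq\tfrac14 .
\end{equation}

\begin{proposition}\label{p:BD}
For small $\e$ and $t\leq T_\e$,
\begin{equation}\label{e:BD}
\cF(t)-\E\tr A_t+\int_0^t\cJ\dd\tau\leq\cF(0)-\E\tr A_0+\int_0^t\E\tr(A^2)\dd\tau .
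\end{equation}
\end{proposition}
\begin{proof}
We move part of the drift into the noise. Let $\dot\theta=-\l\theta+2G(\tau,X)$ with $\theta_0=0$, and set $\tilde W=W-\theta$ and $\tilde Z=Z+\theta$. Then
\[
\dot X=\tilde W+\tilde Z,\qquad \dot{\tilde W}=\l(\tilde U(\tau,X)-\tilde W),\qquad
\mathrm{d}\tilde Z=-\l\tilde Z\dd\tau+\sqrt{2\l}\,\big(\mathrm{d}B+\sqrt2\,\e\,G(\tau,X)\dd\tau\big).
\]
By Girsanov's theorem, the law of a Brownian motion with a bounded adapted drift $h$ has entropy at most $\frac12\E\int|h|^2$ relative to the Wiener measure, see \cite{Lehec}. We apply this conditionally on $(X_0,Z_0)$. Let $\Gamma$ be the law of $Z$ on $C([0,t];\R^n)$. It follows that $(X_0,\tilde Z)$ has a density $q_0$ with respect to $\mathrm{d}x\otimes\Gamma$, and by \eqref{e:G}
\begin{equation}\label{e:cost}
\E\log q_0(X_0,\tilde Z)\leq H(\rho(0))+\e^2\int_0^t\cJ\dd\tau .
\end{equation}

For a fixed continuous path $\zeta$, let $\Phi^\zeta_\tau(y)$ be the position at time $\tau$ for the system
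\[
\dot x=w+\zeta,\qquad \dot w=\l(\tilde U(\tau,x)-w),\qquad x(0)=y,\quad w(0)=u(0,y).
\]
Let $A$ solve \eqref{e:Ric} along this trajectory. Differentiating the system in $y$ shows that $\n_yw=A\n_yx$. Hence
\[
\det\n\Phi_t^\zeta=\exp\int_0^t\tr A\dd\tau>0 .
\]
So $\Phi_t^\zeta$ is a covering map of the torus. It is homotopic to the identity, and is therefore a diffeomorphism.

Since $X_t=\Phi_t^{\tilde Z}(X_0)$, the pair $(X_t,\tilde Z)$ has a density $q_t$ with respect to $\mathrm{d}x\otimes\Gamma$, and
\[
\log q_t(X_t,\tilde Z)=\log q_0(X_0,\tilde Z)-\int_0^t\tr A\dd\tau .
\]
We have $\rho(t)=\int q_t\dd\Gamma$, so $H(\rho(t))\leq\E\log q_t(X_t,\tilde Z)$ by convexity. With \eqref{e:cost} this gives
\[
H(\rho(t))\leq H(\rho(0))+\e^2\int_0^t\cJ\dd\tau-\int_0^t\E\tr A\dd\tau .
\]
Finally, take the trace and the expectation in \eqref{e:Ric}. By \eqref{e:Hphi} and \eqref{e:G},
\[
\E\tr A=-\ddt H(\rho_\phi)+2\e^2\cJ-\e^2\ddt\E\tr A-\e^2\E\tr(A^2).
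\]
Substituting this and dividing by $\e^2$ proves \eqref{e:BD}.
\end{proof}

\begin{corollary}\label{c:BD}
For small $\e$,
\begin{equation}\label{e:BDbound}
\sup_{t\leq T_\e}\big(\cF+\cJ+\|b\|_m^2\big)+\int_0^{T_\e}\big(\cJ+\E|A|^2\big)\dd t\leq C .
\end{equation}
\end{corollary}
\begin{proof}
The operator $\cK h(t)=\l\int_0^te^{-\l(t-\tau)}h(\tau)\dd\tau$ is a contraction on every $L^p(0,t)$. Equation \eqref{e:Ric} reads
\begin{equation}\label{e:Duh}
A_t=e^{-\l t}A_0+\cK\big(\n\tilde U(X)-\e^2A^2\big)(t).
\end{equation}
The first term has norm at most $K$ in $L^2(\R^+)$. The quadratic term is absorbed by \eqref{e:Abound}. Using \eqref{e:diss}, \eqref{e:gradU} and \eqref{e:G}, we obtain
\begin{equation}\label{e:AL2}
\int_0^t\E|A|^2\dd\tau\leq C+C\e^2\int_0^t\cJ\dd\tau .
\end{equation}
Let $\cJ_*=\sup_{[0,T_\e]}\cJ$, which is at most $L^2/\e^2$. By \eqref{e:data}, $|\E\tr A_0|=|\int u(0)\cdot\n\rho(0)|\leq C$. By \eqref{e:Hphi}, \eqref{e:kin} and \eqref{e:G}, $|\E\,\n\cdot\tilde U(X)|\leq C\sqrt{\cJ_*}+2L^2$. So \eqref{e:Duh} gives
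\[
|\E\tr A_t|\leq C+C\sqrt{\cJ_*}+\int_0^t\E|A|^2\dd\tau .
\]
Insert these bounds and Lemma~\ref{l:F0} into \eqref{e:BD}. For small $\e$ the result is
\[
\cF(t)+\frac12\int_0^t\cJ\dd\tau\leq C+C\sqrt{\cJ_*}.
\]
Since $\cJ\leq4L^2\cF$, it follows that $\cJ_*\leq C$. Now \eqref{e:BDbound} follows from \eqref{e:gradrho} and \eqref{e:AL2}.
\end{proof}

\section{Hydrodynamic limit}\label{s:limit}

We now prove Theorem~\ref{t:main}. The letters $\rho,u$ are reserved for the limit. The symbols $s,\bar s,\rho_\phi,j,j_\phi,\uF,U,a,b$ still refer to $f^\e$. Fix $T$ and take $\e$ so small that $T\leq T_\e$. We pass to subsequences freely, and a diagonal argument covers all $T$.

The moments of \eqref{e:FPA} satisfy
\begin{equation}\label{e:moments}
\p_t\rho^\e+\n\cdot j=0,\qquad \p_tj+\n\cdot\Pi=\l(\rho^\e U-j),\qquad \Pi=\int v\otimes v\,f^\e\dd v .
\end{equation}
By the definition of $\uF$, we have $\int s\,a\cdot\chi(\xi)\dd m=0$ for every test field $\chi$. Hence
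\begin{equation}\label{e:visc}
\l\int_\O(\rho^\e U-j)\cdot\chi\dd x=-\int s\,a\cdot\frac{\chi(x+\e z)-\chi(x)}{\e}\dd m .
\end{equation}

\subsection*{Step 1: density}
By \eqref{e:BDbound}, $\bar s$ is bounded in $L^\infty H^1$, so $\rho_\phi$ is bounded in $L^\infty W^{1,1}$. By \eqref{e:moments}, $\p_t\rho_\phi$ is bounded in $L^\infty H^{-k}$ for large $k$. The Aubin-Lions-Simon lemma gives $\rho_\phi\to\rho$ in $C([0,T];L^1)$. Also $\|s-\bar s\|_2\leq\e\|b\|_m+C\e\|\n\bar s\|_2\leq C\e$. Thus
\begin{equation}\label{e:sconv}
s,\ \bar s\to\sqrt\rho\quad\text{in }C([0,T];L^2),\qquad \n\bar s\rightharpoonup\n\sqrt\rho\quad\text{in }L^2((0,T)\times\O).
\end{equation}
The constant in \eqref{e:BDbound} does not depend on $T$, so $\n\sqrt\rho\in(L^\infty\cap L^2)(\R^+;L^2)$.

\subsection*{Step 2: velocity}
By \eqref{e:gradrho}, $j_\phi$ is bounded in $L^2W^{1,1}$. The tensor $\Pi$ is bounded in $L^\infty L^1$, and \eqref{e:visc} is at most $C\|a\|_m\|\n\chi\|_\infty$. So $\p_tj_\phi$ is bounded in $L^2H^{-k}$. It follows that $j_\phi$ converges in $L^2L^1$, and we may assume that $j_\phi$ and $\rho_\phi$ converge a.e.

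Let $u=\lim\uF$ on $\{\rho>0\}$ and $u=0$ elsewhere. By \eqref{e:mom} with $p=4$, for every measurable $E\subset(0,T)\times\O$,
\[
\int_E\rho_\phi|\uF|^2\leq C_T\Big(\int_E\rho_\phi\Big)^{1/2}.
\]
So the functions $\rho_\phi|\uF|^2$ are equi-integrable, and their integrals over $\{\rho=0\}$ tend to zero. By Vitali's theorem,
\begin{equation}\label{e:uconv}
\bar s\,\uF\to\sqrt\rho u\quad\text{in }L^2((0,T)\times\O).
\end{equation}
Fatou's lemma gives the moment bounds stated in the theorem.

Set $\bar P=\bar s(\xi)\uF(\xi)$ and $P=s(x)\uF(\xi)$. We claim that
\begin{equation}\label{e:Pconv}
(1+|z|)(\bar P-\sqrt\rho u)\to0,\qquad (1+|z|)(P-\sqrt\rho u)\to0\qquad\text{in }L^2(\mathrm{d}t\dd m),
\end{equation}
where $\sqrt\rho u$ is evaluated at $x$. The first statement follows from \eqref{e:uconv}, continuity of translations in $L^2$, and dominated convergence in $z$. For the second, note that $\bar P-P=\e b\,\uF(\xi)$ and $(\e b)^2\leq\rho^\e(x)+\rho_\phi(\xi)$. Choose $p$ so that $\delta=1-\frac2q-\frac2p>0$. By the H\"older inequality, \eqref{e:kernel} and \eqref{e:mom},
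\begin{multline*}
\int(1+|z|)^2|\bar P-P|^2\dd m\\
\leq\Big(\int(1+|z|)^q(\e b)^2\dd m\Big)^{\frac2q}\Big(\int|\uF(\xi)|^p(\e b)^2\dd m\Big)^{\frac2p}\|\e b\|_m^{2\delta}\leq C_T\e^{2\delta}.
\end{multline*}
This proves \eqref{e:Pconv}. Since $su^\e=P-\e a$ and $sU=\int P\phi\dd z$, both $su^\e$ and $sU$ converge to $\sqrt\rho u$ in $L^2((0,T)\times\O)$.

\subsection*{Step 3: Maxwellian closure}
Integration by parts in $v$ gives
\[
\Pi-\rho^\e\I-j\otimes U=\int v\otimes\big(\n_vf^\e+(v-U)f^\e\big)\dd v .
\]
The $L^1(\O)$-norm of the right side is at most $C_T\sqrt\cI$, which tends to zero in $L^2(0,T)$ by \eqref{e:diss}. Since $j\otimes U=su^\e\otimes sU$, we obtain $\Pi\to\rho u\otimes u+\rho\I$ in $L^1$. Next,
\[
\|\rho^\e\mu(v-u^\e)-\rho\mu(v-u)\|_{L^1}\leq\|\rho^\e-\rho\|_1+C\|\sqrt\rho\,(su^\e)-s\,(\sqrt\rho u)\|_1 .
\]
Together with \eqref{e:LS}, this completes the proof of \eqref{e:conv}.

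\subsection*{Step 4: viscosity}
By \eqref{e:diss}, $a\rightharpoonup a_*$ in $L^2(\R^+;L^2(m))$. Define
\[
\sT=\frac1\nu\int a_*\otimes z\,\phi\dd z .
\]
The functions $z_k/\sqrt\nu$ are orthonormal in $L^2(\phi)$, so $\nu\|\sT\|_2^2\leq\|a_*\|_m^2$. The initial energies converge, because $\sqrt{\rho_0^\e}$ is bounded in $H^1$. Thus \eqref{e:energy} follows from \eqref{e:diss} by lower semicontinuity.

In \eqref{e:visc}, the factor $s\,(\chi(x+\e z)-\chi(x))/\e$ converges to $\sqrt\rho\,(\n\chi)z$ strongly in $L^2(\mathrm{d}t\dd m)$. So the time integral of \eqref{e:visc} converges to $-\nu\iint\sqrt\rho\,\sT:\n\chi$. We can now pass to the limit in the weak form of \eqref{e:moments}, initial data included.

It remains to prove \eqref{e:T}. We start from the algebraic identity
\begin{equation}\label{e:alg}
s\,a=\frac{j_\phi(\xi)-j(x)}{\e}-(P+\bar P)\,b .
\end{equation}
Let $h(z)$ be either $z_k/\nu$ or $-\p_k\phi/\phi$. In both cases $h$ is odd, $|h|\leq C(1+|z|)$, and $\int zh\phi\dd z=e_k$. Multiply \eqref{e:alg} by $h\phi$ and integrate in $z$. The term $j(x)$ drops out by oddness, and the term with $j_\phi$ converges to $\p_k(\rho u)$ in distributions. By \eqref{e:Pconv} and \eqref{e:BDbound}, we may replace $P+\bar P$ by $2\sqrt\rho u$. Moreover,
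\[
\int b\,h\phi\dd z=\int\frac{\bar s(x+\e z)-\bar s(x)}\e\,h\phi\dd z
\]
is bounded in $L^2$ and converges to $\p_k\sqrt\rho$ in distributions, hence weakly in $L^2$. Therefore
\[
s\int a\,h\phi\dd z\rightharpoonup\p_k(\rho u)-2\sqrt\rho u\,\p_k\sqrt\rho .
\]
The first choice of $h$ gives \eqref{e:T}, and Theorem~\ref{t:main} is proved. \qed

\medskip

By \eqref{e:gradU}, the second choice of $h$ gives a fact needed below:
\begin{equation}\label{e:gradUlim}
\rho^\e\n U\rightharpoonup\sqrt\rho\,\sT\quad\text{weakly in }L^1((0,T)\times\O).
\end{equation}

\section{Classical solutions}

To prove Theorem~\ref{t:strong} it suffices to show that every limit $(\rho,u)$ from Theorem~\ref{t:main} coincides with $(\varrho,w)$. We first pass to the limit in \eqref{e:BD} with sharp constants. The result is a version of the $\kappa$-entropy inequality of \cite{BDZ}, and we then argue by relative entropy as in \cite{BNV}.

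Define $g$ by $\sqrt\rho\,g=2\n\sqrt\rho$. Put $\gamma=\n\log\varrho$, $\Lambda=\n w$, $\bu=(u,g)$ and $\bw=(w,\gamma)$. With $\kappa=2L^2+2/\nu$, consider the symmetric forms
\[
\langle\bu,\bw\rangle=\kappa\,u\cdot w+u\cdot\gamma+g\cdot w+\nu\,g\cdot\gamma,\qquad Q(S,S')=\kappa\nu\,S:S'-\tr(SS').
\]
The first is positive definite because $\kappa\nu>1$. Let $\cB=\frac12\int\rho\langle\bu,\bu\rangle\dd x+\kappa H(\rho)$, with $\cB(0)$ computed from the initial data.

\begin{lemma}\label{l:kappa}
For a.e.\ $t\in(0,T)$,
\begin{equation}\label{e:kappa}
\cB(t)+\int_0^t\!\!\int_\O\Big(\rho|g|^2+2\sqrt\rho\,Q(\sT,\Lambda)-\rho\,Q(\Lambda,\Lambda)\Big)\dd x\dd\tau\leq\cB(0).
\end{equation}
\end{lemma}
\begin{proof}
Add $\kappa$ times the first inequality in \eqref{e:diss} to \eqref{e:BD}. We examine the terms in turn.

\emph{The functional $\cF$.} The initial density is fixed, smooth and positive, so Taylor expansion gives $\cF(0)\to\frac\nu2\int|\n\rho_0|^2/\rho_0$. For $t>0$ we use the variational formula for entropy: for bounded $\Theta$,
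\[
\e^2\cF\geq\int\rho^\e(x)\,\Theta(\xi,z)\dd m-\int_\O\rho_\phi(\xi)\log\Big(\int e^{\Theta(\xi,z)}\phi\dd z\Big)\dd\xi .
\]
Take $\Theta=\e\mathbf 1_{|z|<R}\,z\cdot\chi(\xi)$ with $\chi$ smooth, and set $\nu_R=\frac1n\int_{|z|<R}|z|^2\phi$. Expanding in $\e$, we find $\liminf\cF\geq\nu_R\int\rho(\n\cdot\chi-\frac12|\chi|^2)$. Letting $R\to\infty$ and $\chi\to-g$ in $L^2(\rho)$ gives $\liminf\cF(t)\geq\frac\nu2\int\rho|g|^2$.

\emph{The trace.} We have $\E\tr A_0=-\int u_0\cdot\n\rho_0$. By \eqref{e:Duh}, \eqref{e:G} and \eqref{e:BDbound},
\[
\E\tr A-\cK\Big(\int_\O\rho^\e\,\n\cdot U\dd x\Big)\to0\quad\text{in }L^1(0,T).
\]
Here $\int\rho^\e\n\cdot U=-2\int\bar s\uF\cdot\n\bar s$ is bounded. So \eqref{e:sconv} and \eqref{e:uconv} show that $\E\tr A\to-\int\rho u\cdot g$ in distributions on $(0,T)$.

\emph{The quadratic terms.} Evaluate $\Lambda$ along $X$, so that $|\dot\Lambda|\leq C(1+|V|)$, and set $D=A-\Lambda$. Then $D_0=0$ and
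\[
D=\cK\big(\n\tilde U-\Lambda-\e^2AD-\e^2A\Lambda-\e^2\dot\Lambda\big).
\]
The last two terms and $\n\tilde U-\n U$ tend to zero in mean square on $[0,T]$. By \eqref{e:gradU}, $s(\n U-\Lambda)=-\int(a-s\Lambda z)\otimes\n\phi\dd z$. Using \eqref{e:Abound} and $(4/3)^2<2$, we get
\[
\int_0^t\E|D|^2\dd\tau\leq2L^2\int_0^t\|a-s\Lambda z\|_m^2\dd\tau+o(1).
\]
Now expand
\[
\tr(A^2)=\tr(D^2)+2\tr(A\Lambda)-\tr(\Lambda^2),\qquad
\|a\|_m^2=\|a-s\Lambda z\|_m^2+2\int s\,a\cdot\Lambda z\dd m-\nu\int\rho^\e|\Lambda|^2 .
\]
Since $\kappa\geq2L^2$, the first terms on the right contribute at most $o(1)$ to $\int_0^t(\E\tr(A^2)-\kappa\|a\|_m^2)$. The time integral of $\int s\,a\cdot\Lambda z\dd m$ converges to $\nu\iint\sqrt\rho\,\sT:\Lambda$. By \eqref{e:Ric},
\[
\int_0^t\E\tr\big((A-\n\tilde U)\Lambda\big)\dd\tau=-\e^2\int_0^t\E\tr\big((\dot A+A^2)\Lambda\big)\dd\tau\to0 .
\]
To see this, integrate by parts and use \eqref{e:BDbound} together with $\E|A_t|\leq C/\e$, which follows from \eqref{e:Duh} by the Cauchy-Schwarz inequality. In view of \eqref{e:gradUlim}, we conclude that
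\[
\limsup_{\e\to0}\int_0^t\big(\E\tr(A^2)-\kappa\|a\|_m^2\big)\dd\tau\leq-\int_0^t\!\!\int_\O\big(2\sqrt\rho\,Q(\sT,\Lambda)-\rho\,Q(\Lambda,\Lambda)\big)\dd x\dd\tau .
\]
The integrals on the left are uniformly bounded.

The terms $\cE$ and $\int_0^t\cJ$ are lower semicontinuous. Integrating the inequality against a nonnegative test function of $t$ and applying Fatou's lemma yields \eqref{e:kappa}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:strong}]
Let $\sM(S)=(\nu S,-S^\top)$. The momentum equation, the gradient of the continuity equation, and \eqref{e:T} give
\[
\p_t(\rho\bu)+\n\cdot(\rho\bu\otimes u)+(\rho g,0)=\n\cdot\big(\sqrt\rho\,\sM(\sT)\big)
\]
in distributions. For the smooth solution the same system reads
\begin{equation}\label{e:weq}
(\p_t+w\cdot\n)\bw=\n\cdot\sM(\Lambda)+\sM(\Lambda)\gamma-(\gamma,0).
\end{equation}
Since $\n\gamma$ is symmetric, $\sum_k\langle\sM(S)e_k,\p_k\bw\rangle=Q(S,\Lambda)$ for every matrix $S$. Testing the weak equations with smooth functions, we obtain
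\begin{align*}
\ddt\int\rho\big(\tfrac12\langle\bw,\bw\rangle-\langle\bu,\bw\rangle\big)&=\int\rho\langle\bw-\bu,(\p_t+u\cdot\n)\bw\rangle+\int\rho\,g\cdot(\kappa w+\gamma)+\int\sqrt\rho\,Q(\sT,\Lambda),\\
-\kappa\ddt\int\rho\log\varrho&=-\kappa\int\rho\big((u-w)\cdot\gamma+g\cdot w\big).
\end{align*}
We also have
\begin{equation}\label{e:ibp}
\int\rho\big\langle\bw-\bu,\ \n\cdot\sM(\Lambda)+\sM(\Lambda)g\big\rangle=\int\big(\sqrt\rho\,Q(\sT,\Lambda)-\rho\,Q(\Lambda,\Lambda)\big).
\end{equation}
Indeed, the part with $\bw$ is an integration by parts. The part with $u$ is \eqref{e:T} tested against $\kappa\nu\Lambda-\Lambda^\top$. The part with $g$ vanishes because $\Lambda-\Lambda^\top$ is antisymmetric.

Consider the relative entropy
\[
\cR=\frac12\int\rho\langle\bu-\bw,\bu-\bw\rangle+\kappa\int\rho\log\frac\rho\varrho
=\cB+\int\rho\big(\tfrac12\langle\bw,\bw\rangle-\langle\bu,\bw\rangle-\kappa\log\varrho\big),
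\]
which vanishes initially. Add the two evolution identities to \eqref{e:kappa}, and use \eqref{e:weq} and \eqref{e:ibp}. The terms with $Q$ cancel, and the pressure terms sum to $-\rho|g-\gamma|^2$. For a.e.\ $t$ we are left with
\[
\cR(t)\leq\int_0^t\!\!\int_\O\rho\big\langle\bw-\bu,\ (u-w)\cdot\n\bw-\sM(\Lambda)(g-\gamma)\big\rangle\dd x\dd\tau\leq C\int_0^t\cR\dd\tau ,
\]
where $C$ depends on the smooth solution. By Gr\"onwall's Lemma, $\cR=0$.
\end{proof}

\section{Relaxation}

\begin{proof}[Proof of Theorem~\ref{t:relax}]
After a Galilean transformation, which at most doubles $K$, we may assume $\bar u^\e=0$. The entropy $\cH$ is bounded and non-increasing, and it dominates $\frac12\|f^\e-\mu\|_{L^1}^2$. So it suffices to show that $\cH(T)\leq CT^{-\alpha}$ for $1\leq T\leq T_\e$.

By \eqref{e:diss} and \eqref{e:BDbound}, there is a time $t\leq T$ at which $\|a\|_m^2+\cJ+\cI\leq C/T$. The log-Sobolev inequality on $\O$ gives $H(\rho^\e)=\e^2\cF+H(\rho_\phi)\leq C\e^2+C\cJ$. Hence, by \eqref{e:LS} and \eqref{e:kin},
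\[
\cH(T)\leq\cH(t)\leq\frac CT+\frac12\int_\O\rho_\phi|\uF|^2\dd x .
\]
Let $r=1+1/n$. Since $\int j_\phi=0$ and $\int\bar s^2=1$, the Sobolev-Poincar\'e inequalities and \eqref{e:gradrho} give
\[
\|j_\phi\|_r+\|\bar s-1\|_{2r}\leq CT^{-1/2}.
\]
Thus the set $E=\{\bar s<1/2\}$ has measure at most $CT^{-r}$. By \eqref{e:mom} and the H\"older inequality,
\[
\int_E\rho_\phi|\uF|^2\dd x\leq C_p\,T^{1-r(1-2/p)}.
\]
On the complement of $E$, the norm of $\uF$ in $L^r(\rho_\phi)$ is at most $C\|j_\phi\|_r\leq CT^{-1/2}$, and its norm in $L^p(\rho_\phi)$ is at most $C_pT^{1/2}$. Interpolation gives
\[
\int_{\O\setminus E}\rho_\phi|\uF|^2\dd x\leq C_p\,T^{1-2\vartheta},\qquad \frac12=\frac\vartheta r+\frac{1-\vartheta}p .
\]
Both exponents of $T$ tend to $1-r=-1/n$ as $p\to\infty$. A large fixed $p$ proves the estimate.

The estimate passes to the limit and gives $\|\rho(t)-1\|_1^2\leq Ct^{-\alpha}$. Combined with convergence on bounded intervals, this proves that $\rho^\e\to\rho$ uniformly on $[0,\infty)$.
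\end{proof}

\section{Appendix: The agent-based system}

\begin{proof}[Proof of Corollary~\ref{c:agents}]
For fixed $\e$ the mean-field limit follows from the classical coupling argument \cite{Sz}. Let $(X_i,V_i)$ solve \eqref{e:agents} with $U$ in place of $U^N$, with the same data and the same Brownian motions. These processes are independent and have law $f^\e(t)$. Let $\hat\rho_\phi,\hat\jmath_\phi,\hat U$ be the fields of their empirical measure, and set
\[
d_N^2=\frac1N\sum_i\big(|x_i-X_i|^2+|v_i-V_i|^2\big),\qquad M_N^2=\frac1N\sum_i|V_i|^2 .
\]
We work on $[0,1/\e]$, with constants depending on $\e$.

The kernel $\phi_\e$ is smooth and bounded below, so $\|U^N-\hat U\|_\infty\leq C_\e(1+M_N)d_N$. At each point, $\hat\jmath_\phi-\uF\hat\rho_\phi$ is an average of $N$ independent centered variables of bounded variance. Hence
\[
\E\|\hat U-U\|_\infty\leq C_\e\,\E\|\hat\jmath_\phi-\uF\hat\rho_\phi\|_1\leq C_\e N^{-1/2}.
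\]
Since $U$ is Lipschitz,
\[
\dot d_N\leq C_\e(1+M_N)d_N+C_\e\|\hat U-U\|_\infty,\qquad d_N(0)=0 .
\]
The expectation of $\int M_N\dd t$ is bounded independently of $N$. By Gr\"onwall's Lemma, $\sup_td_N\to0$ in probability as $N\to\infty$.

By the law of large numbers, we can therefore choose $N(\e)$ so that for $N\geq N(\e)$ the bounded Lipschitz distance between $f^{\e,N}$ and $f^\e$ has integral at most $\e$ over $[0,1/\e]$, with probability at least $1-\e$. The corollary now follows from Theorem~\ref{t:main}.
\end{proof}

\end{document}
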